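\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{mainprop}[mainthm]{Proposition}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\newtheorem{question}{Question}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\PMCG}{PMCG}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\tw}{tw}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Coarse geometry of translatable surfaces: Rigidity of the bi-infinite flute}
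\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bi-infinite flute has no nondisplaceable subsurface, and its mapping class group has no nonelementary continuous action on a hyperbolic space. The group maps onto the homeomorphism group of the space of ends, which is quasi-isometric to the Hamming cube. We prove that the mapping class group is nevertheless quasi-isometrically rigid: every quasi-isometry lies at bounded distance from a unique extended mapping class.

It follows that every Polish group quasi-isometric to this group maps to the extended mapping class group by a homomorphism that is a quasi-isometry, and that the flute and the infinite-genus ladder have mapping class groups that are not quasi-isometric. We also answer a question of Domat, Hoganson and Lyman. The proof recovers the surface from loops of bounded length and unbounded area.
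\end{abstract}

\section{Introduction}

The \emph{bi-infinite flute} $\Sigma$ is an infinite cylinder with a discrete sequence of punctures running out both of its ends. Its space of ends is the countable Stone space $X_{1,2}=\Z\cup\{\pm\infty\}$. Domat, Hoganson and Lyman \cite{DHL} proved that $\Homeo(X_{1,2})$ is quasi-isometric to the Hamming cube, as is every unbounded, CB-generated homeomorphism group of a countable Stone space. The coarse geometry of these groups thus retains almost nothing about the space. They single out the flute as a surface for which existing methods cannot even decide whether $\MCG(\Sigma)\to\Homeo(X_{1,2})$ is a quasi-isometry. We show that the coarse geometry of $\MCG(\Sigma)$ retains the whole surface.

Let $\X$ be the graph whose vertices are the curves separating the two ends of the cylinder, with an edge between two curves that cobound a once-punctured annulus. Schaffer-Cohen \cite{SC} proved that orbit maps $\MCG(\Sigma)\to\X$ are quasi-isometries. The extended mapping class group $\MCG^\pm(\Sigma)$, which allows reversal of orientation, also acts on $\X$.

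\begin{mainthm}\label{thm:main}
For every $K$ there is a constant $C$ such that each $K$-quasi-isometry of $\X$ is within distance $C$ of an element of $\MCG^\pm(\Sigma)$. Distinct elements of $\MCG^\pm(\Sigma)$ are at unbounded distance from one another as maps of $\X$. In particular, the quasi-isometry group of $\MCG(\Sigma)$ is $\MCG^\pm(\Sigma)$.
\end{mainthm}

As usual, a theorem of this kind constrains every group with the same geometry.

\begin{maincor}\label{cor:groups}
Let $G$ be a CB-generated Polish group quasi-isometric to $\MCG(\Sigma)$. There is a homomorphism $\rho\colon G\to\MCG^\pm(\Sigma)$ that is a quasi-isometry. In particular, its kernel is coarsely bounded and its image is cobounded.
\end{maincor}

\begin{proof}
Let $q\colon G\to\X$ be a quasi-isometry with coarse inverse $\bar q$. For $g\in G$, the map $q\circ g\circ\bar q$ is a quasi-isometry of $\X$ with constants independent of $g$. It is therefore uniformly close to a unique $\rho(g)\in\MCG^\pm(\Sigma)$. Uniqueness makes $\rho$ a homomorphism, and $\rho(g)q(1)$ is uniformly close to $q(g)$.
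\end{proof}

The next corollary concerns the \emph{ladder}, the surface with exactly two ends, both accumulated by genus.

\begin{maincor}\label{cor:ladder}
The group $\MCG(\Sigma)$ is quasi-isometric neither to $\Homeo(X_{1,2})$ nor to the mapping class group of the ladder.
\end{maincor}

\begin{proof}
The previous proof constructs $\rho$ for any group acting isometrically on a space quasi-isometric to $\X$. Elements of $\ker\rho$ have uniformly bounded displacement on that space. Also, the alternating group $A_5$ does not embed in $\MCG^\pm(\Sigma)$. Being simple, it would preserve the orientation and both ends of the cylinder. By Nielsen realization \cite{ACCL} it would then act faithfully on the sphere, preserving orientation and fixing a point, and so would be cyclic.

Let $A_5$ permute the coordinates of the Hamming cube freely. Each nontrivial element has unbounded displacement, so the cube is not quasi-isometric to $\X$.

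The ladder is a regular $A_5$-cover of itself, so its mapping class group $G$ contains $A_5$. The group $G$ is quasi-isometric to the graph of curves separating the two ends, where adjacent curves cobound a surface of genus one \cite{SC}. It suffices to show that $\rho$ would be injective. Fix a vertex $x$, and let $W_n$ be a compact subsurface with two boundary curves and with genus $n$ on each side of $x$. A nontrivial $g\in\ker\rho$ moves some curve $c$, and then $T_{gc}T_c^{-1}\in\ker\rho$. For large $n$, the kernel therefore meets $\MCG(W_n)$ in a noncentral normal subgroup, which contains a pseudo-Anosov $h$ \cite{Ivanov}. Every vertex at distance less than $n$ from $x$ cuts $W_n$. Projecting to the curve graph of $W_n$ shows that high powers of $h$ move $x$ by at least $n$. For large $n$ this contradicts the bound on displacement.
\end{proof}

Question 1 of \cite{DHL} asks whether the pure mapping class group of the flute is coarsely bounded in $\MCG(\Sigma)$. This much does not need Theorem \ref{thm:main}.

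\begin{mainprop}\label{prop:pure}
The subgroup $\PMCG(\Sigma)$ is not coarsely bounded in $\MCG(\Sigma)$.
\end{mainprop}

\begin{proof}
Fix $x\in\X$ and a disc $U$ with $n\ge2$ punctures on each side of $x$. Every vertex at distance less than $n$ from $x$ cuts $U$. As above, high powers of a pure pseudo-Anosov of $U$ move $x$ by at least $n$.
\end{proof}

\subsection{A guiding example}

Let $D$ be a disc containing $n$ punctures, where $n$ is large, and let $x$ be a vertex of $\X$ with $D$ on its right. Pushing $x$ across $D$, one puncture at a time, gives a path $\gamma$ of length $n$. The Dehn twist $T$ about $\partial D$ fixes both endpoints of $\gamma$. Hence $T^m\gamma$ and $\gamma$ form a loop of length $2n$ for every $m$.

The two paths have the same image in the Hamming cube. In $\X$, the loop is hard to fill. A vertex that crosses $\partial D$ has a twisting number, which changes by a bounded amount along each edge. This number can be reset only on the set $M(D)$ of vertices disjoint from $D$. That set has two pieces, one for each side on which $D$ can lie, and they are distance $n$ apart. A short loop cannot visit both pieces. It follows that the number of short loops needed to fill our loop grows linearly with $m$.

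For large $m$ the loop locates $M(D)$. It can be slid to any point of $M(D)$ across relatively few short loops, but it cannot be slid off $M(D)$. Moreover, $M(D)$ determines $D$ \emph{exactly}, even when it is known only up to finite Hausdorff distance. Quasi-isometries respect length and filling area. The main work is to prove that every bounded loop that is hard to fill, and that can slide arbitrarily far, is built from loops of roughly this kind.

\subsection{History and motivation}

Quasi-isometric rigidity for mapping class groups of finite-type surfaces is due to Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham}; see also Bowditch \cite{Bow}. Rafi--Schleimer \cite{RS} deduced rigidity of the curve graph. Their work shows that a quasi-isometry of a locally infinite graph can detect large subsurface projections hidden inside a bounded set. That idea underlies this paper.

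Rosendal's theory \cite{Ros} and the work of Mann--Rafi \cite{MR} give many big mapping class groups a canonical quasi-isometry type. Describing and classifying these types is Problem 2.46(b) of the new Kirby list (see \cite{DHL}) and is also raised in \cite{Ros26}. Much is known about coarse invariants, including rank and asymptotic dimension \cite{GRV,KS}, divergence \cite{BQR} and hyperbolicity \cite{SC,BV}. These invariants are far too crude to recover a surface.

\subsubsection{Translatable surfaces}

Most tools in this subject begin with a nondisplaceable subsurface. The \emph{translatable} surfaces of \cite{SC}, such as the flute and the ladder, have none, and their mapping class groups have no nonelementary continuous actions on hyperbolic spaces \cite{HQR}. The finite-type proofs do not apply either, because they use flats of maximal dimension and the rank here is infinite \cite{GRV}. We know of no earlier rigidity theorem for a translatable surface. Our proof uses neither a hyperbolic action nor a finite-type quotient, and it does not rely on the finite-type rigidity theorem.

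\subsubsection{Sources of the method}

Webb \cite{Webb} used subsurface projections to find bounded loops of unbounded area in arc complexes. Our filling theorem is modeled on the use of lattices and Helly graphs for Artin groups by Huang--Osajda \cite{HO} and Haettel \cite{Hae}. The final combinatorial step uses a form of the sharing pairs of Brendle--Margalit \cite{BM}.

\subsection{Organization and outline}

Section \ref{sec:background} sets up notation, including an ultrapower that handles the uniformity of constants. In Section \ref{sec:filling} we show that a loop of bounded length is a bounded sum of loops, each lying in an annulus with boundedly many punctures. Section \ref{sec:walls} refines this to a normal form in terms of discs that the loop cannot be slid away from. In Section \ref{sec:discs} we apply the normal form to the image of the loop in the guiding example, and show that a quasi-isometry permutes the large discs. Section \ref{sec:reconstruct} turns this permutation into a homeomorphism and proves Theorem \ref{thm:main}. Section \ref{sec:further} discusses what remains open.

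\section{Background}\label{sec:background}

\subsection{Coarse geometry}

We refer to \cite{Ros} for coarsely bounded (CB) sets and for the quasi-isometry type of a CB-generated Polish group. For an integer $K\ge1$, a map $f$ on the vertices of $\X$ is a \emph{$K$-quasi-isometry} if it is $K$-Lipschitz and there is a $K$-Lipschitz map $\bar f$ such that $f\bar f$ and $\bar ff$ move each vertex by at most $K$. We write $N_r(A)$ for the closed $r$-neighborhood of $A$.

Chains and cycles are one-dimensional with integer coefficients, and paths are regarded as chains. For a cycle $z$, let $\area_L(z)$ be the least number of closed paths of length at most $L$ whose sum is $z$. Sending each edge to a geodesic extends $f$ to a map $f_\#$ on chains. For a cycle $z$, the difference $\bar f_\#f_\#z-z$ is a sum of closed paths of length at most $4K^2$, one for each edge of $z$.

\subsection{The flute and its graph}

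Write $\Sigma=(\R/\Z\times\R)\setminus(\{0\}\times\Z)$, and let $e_-$ and $e_+$ be the left and right ends of the cylinder. Curves and subsurfaces are essential and are taken up to isotopy. To compare them, we use geodesic representatives in a fixed complete hyperbolic metric.

A curve that separates $e_-$ from $e_+$ is an \emph{equator}. Every other curve bounds a disc containing finitely many punctures, at least two. The word \emph{disc} will refer to such a region.

For equators, write $x\le y$ if $x=y$, or if they are disjoint and $x$ is to the left of $y$. They then cobound an annulus $[x,y]$, called an \emph{interval}. We use the same symbol for the set of equators in this annulus. The equators form a lattice: $x\wedge y$ bounds the component of $\Sigma\setminus(x\cup y)$ containing $e_-$, and $x\vee y$ is defined likewise using $e_+$.

A \emph{block} is a disc or an interval. Its \emph{weight} $|Y|$ is the number of punctures it contains. Each edge of $\X$ \emph{moves} one puncture from one side to the other. Hence the distance between two equators is at least the number of punctures on which they disagree, with equality when they are comparable. A path is \emph{monotone} if it is increasing.

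For a block $Y$, let $M_-(Y)$ be the set of equators having $Y$ entirely on their right, and let $M_+(Y)$ be the set having $Y$ entirely on their left. Put
\[ M(Y)=M_-(Y)\cup M_+(Y). \]
Thus $M_-([a,b])=\{x\le a\}$ and $M_+([a,b])=\{x\ge b\}$. The two sets $M_\pm(Y)$ are distance $|Y|$ apart. Each is connected, as one sees by passing through a meet or a join. The group $\PMCG(Y)$ of mapping classes supported in $Y$ and fixing every puncture fixes $M(Y)$ pointwise.

\begin{DEF}
If $Y=[a,b]$, a \emph{$Y$-path} is a monotone path from $a$ to $b$. If $Y$ is a disc, a \emph{$Y$-path} is a monotone path of length $|Y|$ from $M_-(Y)$ to $M_+(Y)$, each of whose vertices meets $\partial Y$ at most twice. A \emph{$Y$-twist} is a cycle $(g-1)\gamma=g\gamma-\gamma$, where $\gamma$ is a $Y$-path and $g\in\PMCG(Y)$.
\end{DEF}

If $Y$ is a disc, each vertex of $M(Y)$ is an endpoint of a $Y$-path. For any block, $\PMCG(Y)$ has finitely many orbits on the $Y$-paths with given endpoints, since an orbit is determined by the order in which the punctures move.

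Let $z=\sum n_ee$ be a cycle in an interval $[a,b]$, where $e$ runs from $v$ up to $v'$. Choose monotone paths $\alpha_v$ from $a$ to $v$ and $\beta_v$ from $v$ to $b$. Then
\begin{equation}\label{eq:monotone}
z=\sum n_e\big((\alpha_v+e+\beta_{v'})-(\alpha_{v'}+\beta_{v'})\big).
\end{equation}
So $z$ is a sum of differences of monotone paths from $a$ to $b$.

\begin{lem}\label{lem:standard}
Every cycle $z$ in $\X$ has $\area_4(z)<\infty$.
\end{lem}

\begin{proof}
The cycle lies in some interval, so by \eqref{eq:monotone} it suffices to treat a difference of two monotone paths across that interval. The mapping class group of the interval acts transitively on such paths. Given one path $x_0,\dots,x_k$, this group is generated by the twists about the $x_i$ and by half twists supported in the intervals $[x_{i-1},x_{i+1}]$. Each generator changes at most one vertex of the path.
\end{proof}

If the boundary of a chain $\sigma$ is supported in $M(Y)$, its \emph{crossing number} is the sum of the coefficients of $\partial\sigma$ on $M_+(Y)$.

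\begin{lem}\label{lem:slide}
Let $\gamma$ be a $Y$-path, and let $\sigma$ be a chain with boundary in $M(Y)$ and crossing number $m$. Then $\area_4\big((g-1)(\sigma-m\gamma)\big)$ is bounded independently of $g\in\PMCG(Y)$.
\end{lem}

\begin{proof}
Since $M_\pm(Y)$ are connected, there is a chain $\tau$ in $M(Y)$ such that $z=\sigma-m\gamma+\tau$ is a cycle. We have $(g-1)\tau=0$, so the area in question is at most $2\area_4(z)$.
\end{proof}

\subsection{Subsurface projections}

A \emph{subsurface} is connected, of finite type, and not a pair of pants. Its complexity is the number of curves in a pants decomposition, and annuli have complexity $0$. The annulus about a boundary curve of $V$ counts as contained in $V$. The \emph{hull} of $V$ is the smallest block containing it, obtained by filling in its complementary discs. We define $\PMCG(V)$ as for blocks.

A multicurve \emph{cuts} $U$ if it cannot be isotoped off $U$. Edges and monotone paths are multicurves. We write $d_U$ for the distance between projections to the curve graph of $U$ \cite{MM}, and we use the following facts.
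\begin{itemize}
\item[(P1)] If $u$ and $v$ cut $U$, then $d_U(u,v)$ is bounded in terms of $i(u,v)$ alone.
\item[(P2)] If $U\not\subset V$ is disjoint from $V$ and $g\in\PMCG(V)$, then $d_U(u,gu)$ is uniformly bounded.
\item[(P3)] The curve graph of $U$ is connected, and $\PMCG(U)$ has unbounded orbits on it.
\item[(P4)] If $Y\subset\hull(U)$, then every equator outside $M(Y)$ cuts $U$.
\end{itemize}
The first three are standard. The last holds because an equator that misses $U$ cannot lie in a complementary disc of $U$, and so lies in $M(\hull(U))\subset M(Y)$.

\subsection{Ultrapowers}

We need to study loops whose lengths are bounded while all other data vary. Fix a nonprincipal ultrafilter on $\mathbb N$. A \emph{nonstandard} curve, puncture, mapping class or integer is a sequence of such objects, up to agreement on a set in the ultrafilter. Relations are evaluated termwise, and constant sequences are called \emph{standard}. A nonstandard number is \emph{finite} if it is bounded on a set in the ultrafilter.

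The nonstandard equators form a graph $\X^*$. Any statement about $\X$ with uniform constants holds in $\X^*$. We adopt two conventions.
\begin{itemize}
\item Paths, chains and sums in $\X^*$ are finite in the ordinary sense.
\item Nonstandard blocks have finite weight, and nonstandard subsurfaces have hulls of finite weight.
\end{itemize}
We write $\PMCG(V)^*$ for the nonstandard pure mapping classes supported in $V$. Twists in $\X^*$ are formed with these.

Let $B_L$ be the group of cycles in $\X^*$ generated by closed paths of length at most $L$. Write $z\equiv_kz'$ when $z-z'\in B_{2k}$. A $K$-quasi-isometry satisfies $f_\#(B_L)\subset B_{KL}$.

A finite collection of nonstandard curves is \emph{tame} if it lies in one interval and its pairwise intersection numbers are finite. A finite-type surface carries only finitely many collections of bounded size and bounded intersection numbers, up to homeomorphism. Hence a nonstandard homeomorphism takes any tame collection to a standard one, and we may treat it as standard. In particular, tame cycles lie in $B_4$, and Lemma \ref{lem:slide} gives
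\begin{equation}\label{eq:slide}
(g-1)\sigma\equiv_2m(g-1)\gamma\qquad\text{for all }g\in\PMCG(Y)^*
\end{equation}
whenever $\sigma$, $\gamma$ and $\partial Y$ together are tame.

\begin{lem}\label{lem:move}
Suppose that $u$ and $\partial V$ together are tame, and let $g\in\PMCG(V)^*$. If $U\not\subset V$, and both $u$ and $gu$ cut $U$, then $d_U(u,gu)$ is finite.
\end{lem}

\begin{proof}
If $\partial V$ cuts $U$, apply (P1), noting that $i(gu,\partial V)=i(u,\partial V)$. Otherwise apply (P2).
\end{proof}

\section{Filling cycles}\label{sec:filling}

A loop of bounded length may wind around arbitrarily many punctures. The purpose of this section is to break it into boundedly many loops that do not.

\begin{thm}\label{thm:fill}
For $k\ge2$, the group $B_{2k}$ is generated by the cycles of $\X^*$ that lie in intervals of weight at most $k$.
\end{thm}

A graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. It is \emph{clique-Helly} if the same holds for maximal cliques. We use the following theorem of Chalopin--Chepoi--Hirai--Osajda \cite[Chapter 3]{CCHO}: \emph{a connected clique-Helly graph is Helly if the complex obtained by filling in its triangles is simply connected.} The graph need not be locally finite.

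Fix an equator $\alpha$ and a finite set $P$ of punctures, and let $\Sigma_P$ be the surface obtained by filling in $P$. Let $\F$ be the set of equators that become isotopic to $\alpha$ in $\Sigma_P$. An \emph{$\F$-interval} is an interval with endpoints in $\F$. It contains only punctures of $P$, and all of its equators belong to $\F$. Let $\Delta$ be the graph with vertex set $\F$ in which two equators are adjacent when they lie in a common $\F$-interval.

\begin{lem}\label{lem:clique}
The graph $\Delta$ is clique-Helly, and each of its cliques lies in an $\F$-interval.
\end{lem}

\begin{proof}
Let $A\to\Sigma_P$ be the annular cover associated to $\alpha$. The geodesic representative in $\Sigma$ of each $x\in\F$ has a unique closed lift $\tilde x\subset A$. An $\F$-interval, with its punctures filled in, lifts homeomorphically to $A$. So if $x$ and $y$ are adjacent in $\Delta$, the covering map is injective on $\tilde x\cup\tilde y$.

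Injectivity is a condition on pairs of points. Thus, for a finite clique, the covering map embeds the union of all the closed lifts, and also a thin regular neighborhood of that union. The two outermost boundary circles of this neighborhood project to disjoint curves that avoid $P$ and are homotopic to $\alpha$ in $\Sigma_P$. These curves cobound an annulus in $\Sigma_P$. Its lift is the annulus between the two circles, so it contains the clique.

A strictly increasing chain of $\F$-intervals has strictly increasing weights, bounded by $|P|$. Hence infinite cliques also lie in $\F$-intervals, and the maximal cliques are $\F$-intervals.

Suppose the $\F$-intervals $[a_i,b_i]$ intersect pairwise. Then $a_i\le b_j$ for all $i$ and $j$. The finite joins of the $a_i$ that include $a_1$ lie in $[a_1,b_1]$, so there is a largest one. It belongs to every $[a_i,b_i]$.
\end{proof}

\begin{lem}\label{lem:sc}
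Each component of the triangle complex of $\Delta$ is simply connected.
\end{lem}

\begin{proof}
Consider a closed path in $\Delta$. Realize each of its edges by an isotopy in $\Sigma_P$, supported in the annulus given by an $\F$-interval. The result is a loop of embedded circles in a compact subsurface of $\Sigma_P$, which we may take to have negative Euler characteristic. In such a surface, the space of unparametrized embedded circles isotopic to a given noncontractible circle is contractible \cite{Gramain}. So the loop extends to a family of circles parametrized by a $2$-disc.

Each circle has an annular neighborhood in $\Sigma_P$ whose boundary avoids $P$, and this neighborhood contains all nearby circles. Triangulate the parameter disc so finely that the circles over each triangle lie in the interior of one such annulus. Perturb the circles at the vertices to avoid $P$. This gives a simplicial map from the disc to the triangle complex. Its boundary is obtained from the original path by replacing each edge with a path in a clique containing that edge. The original path is therefore null-homotopic.
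\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
Cycles in intervals of weight at most $k$ belong to $B_{2k}$ by \eqref{eq:monotone}.

Conversely, let $c$ be a closed path in $\X$ of length $n\le2k$, based at $\alpha$. Let $P$ be the set of punctures that it moves. Each is moved at least twice, so $|P|\le k$. Then $c$ is a closed path in $\Delta$, and the component of $\Delta$ containing it is Helly by the two lemmas.

Triangulate the annulus $(\Z/n)\times\{0,\dots,n\}$ by adding a diagonal to each square, and cone off its top. The boundary circle of the resulting disc is isometrically embedded in the $1$-skeleton. The Helly property lets us extend $c$ to a $1$-Lipschitz map from this disc to $\Delta$, one vertex at a time. Thus $c$ is a sum of at most $2n^2+n$ triangles of $\Delta$.

Replace each edge $xy$ of $\Delta$ by a path in $\X$ that descends from $x$ to $x\wedge y$ and then ascends to $y$. This leaves $c$ unchanged. By Lemma \ref{lem:clique}, each triangle becomes a closed path of length at most $6k$ in an interval of weight at most $k$. All these bounds depend only on $k$, so the conclusion passes to $\X^*$.
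\end{proof}

\begin{cor}\label{cor:twists}
Every cycle in $\X^*$ is congruent modulo $B_4$ to a sum of twists.
\end{cor}

\begin{proof}
By Theorem \ref{thm:fill} and \eqref{eq:monotone}, it suffices to treat $\gamma'-\gamma$, where $\gamma$ and $\gamma'$ are $Y$-paths for an interval $Y$. Choose $g\in\PMCG(Y)^*$ so that $g\gamma$ and $\gamma'$ together are tame. Then $\gamma'-\gamma\equiv_2(g-1)\gamma$.
\end{proof}

\section{Walls}\label{sec:walls}

Throughout this section, all objects may be nonstandard, and an integer $k\ge2$ is fixed.

\begin{DEF}
A disc $D$ is a \emph{wall} of a cycle $z$ if, for every integer $m\ne0$, every cycle $z'\equiv_kmz$ has a vertex in $M(D)$.
\end{DEF}

Any disc contained in a wall is a wall. Our aim is the following normal form.

\begin{thm}\label{thm:normal}
Let $z$ be a cycle in $\X^*$. Suppose that for every interval $Y$, some cycle $z'\equiv_kz$ misses one of the sets $M_\pm(Y)$. Then $z\equiv_k\sum_jz_j$, where each $z_j$ is a $D_j$-twist and each $D_j$ is a wall of $z$.
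\end{thm}

\subsection{Labels}

Fix a puncture $p$. A \emph{$p$-edge} is an edge that moves $p$, oriented in the increasing direction. Let \emph{parallelism} be the equivalence relation on $p$-edges generated by lying in a common interval. A cycle in a single interval has signed count of $p$-edges equal to zero. By Theorem \ref{thm:fill}, we obtain:
\begin{equation}\label{eq:parallel}
\text{in any cycle, the signed count of edges in each parallel class is zero.}
\end{equation}

Let $Y$ be a block containing $p$, with $|Y|>k$. Each $p$-edge has an endpoint outside $M(Y)$, so by (P4) it cuts every subsurface whose hull contains $Y$. Two $p$-edges $e$ and $e'$ have the same \emph{$Y$-label} if they are parallel and $d_U(e,e')$ is finite for every such subsurface $U$. For a chain $z$, let $\lambda_Y(z)$ be the signed sum of the labels of its $p$-edges, in the free abelian group on the labels.

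\begin{lem}\label{lem:labels}
We have $\lambda_Y(z)=0$ in each of the following cases.
\begin{enumerate}
\item The cycle $z$ lies in $B_{2k}$.
\item The cycle $z$ misses $M(Y)$, or $Y$ is an interval and $z$ misses one of $M_\pm(Y)$.
\item The cycle $z$ is a $Y'$-twist, where $Y\not\subset Y'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ denote any subsurface whose hull contains $Y$.

(1) By Theorem \ref{thm:fill}, we may assume that $z$ lies in an interval $J$ of weight at most $k$, and that $p\in J$. If $\partial J$ did not cut $U$, then $J$ would contain $\hull(U)$, which is too heavy. So $\partial J$ cuts $U$, and by (P1) all $p$-edges in $J$ have the same label.

(2) We may assume that $z$ is a closed path. If it misses $M(Y)$, then all its vertices cut $U$. Two of its $p$-edges then have the same label exactly when they are parallel, and \eqref{eq:parallel} applies.

Suppose now that $Y=[a,b]$ and that $z$ meets $M_-(Y)$ but not $M_+(Y)$; the other case is symmetric. Cut $z$ at its visits to $M_-(Y)$. Within each piece, labels are again determined by parallelism. Filling in all punctures to the right of $a$ defines a $1$-Lipschitz retraction onto $M_-(Y)$. So each piece can be closed up by a path in $M_-(Y)$, and such a path has no $p$-edges. Apply \eqref{eq:parallel} to each piece.

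(3) Write $z=(g-1)\gamma$. By (1), we may assume that $|Y'|>k$. If $p\notin Y'$, there are no $p$-edges. Otherwise $\gamma$ has a single $p$-edge $e$, which is parallel to $ge$. Since $U\not\subset Y'$, Lemma \ref{lem:move} shows that $d_U(e,ge)$ is finite.
\end{proof}

\subsection{Moves}

We next show that paths with equal labels differ by simpler twists. For multicurves $u$ and $u'$, we call $u\to u'$ a \emph{tame move} if $u$ and $u'$ together are tame. We call it a \emph{$V$-move} if $u$ and $\partial V$ together are tame and $u'\in\PMCG(V)^*u$.

Consider a set $\mathcal M$ of multicurves and two families of subsurfaces $\mathcal L\subset\mathcal W$ with these properties:
\begin{itemize}
\item all three are invariant under $\PMCG(V)^*$ for each $V\in\mathcal W$;
\item a subsurface of a member of $\mathcal W$ is in $\mathcal W$;
\item a member of $\mathcal W$ containing a member of $\mathcal L$ is in $\mathcal L$;
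\item every member of $\mathcal M$ cuts every member of $\mathcal L$.
\end{itemize}

\begin{lem}\label{lem:chain}
Suppose that $u$ and $u'$ are joined within $\mathcal M$ by a finite sequence of tame moves and $V$-moves with $V\in\mathcal W$. If $d_U(u,u')$ is finite for all $U\in\mathcal L$, then they are joined by such a sequence in which no $V$ belongs to $\mathcal L$.
\end{lem}

\begin{proof}
We induct on the multiset of complexities of the members of $\mathcal L$ that occur in the sequence. Let $V$ be one of maximal complexity.

Suppose first that $V$ occurs twice, in a move $v\to gv$ and a later move $w\to g'w$. Delete the first move, and apply $g^{-1}$ to all the moves between the two. This gives a sequence from $v$ to $g^{-1}w$, and $g^{-1}w\to g'w$ is a $V$-move. The multiset has decreased.

Suppose instead that $V$ occurs once, in a move $v\to gv$. No other subsurface in the sequence contains $V$. By (P1) and Lemma \ref{lem:move}, every other move changes the projection to $V$ by a finite amount. Hence $d_V(v,gv)$ is finite.

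Treat $v$ and $V$ as standard. If $V$ is an annulus, then $g$ is a finite power of the twist, and the move is tame. Otherwise $\PMCG(V)$ acts on the connected curve graph of $V$ with finitely many orbits of vertices and edges. The usual Milnor--Schwarz argument then writes $g$ as a finite product of standard elements of $\PMCG(V)$ and nonstandard elements fixing standard curves in $V$. An element of the second kind is a product of elements supported on the two sides of the curve. When a side is a pair of pants, we use its boundary annuli instead. Applying the partial products to $v$ replaces the $V$-move by tame moves and moves of smaller complexity.
\end{proof}

We apply this lemma twice: first inside a block, and then outside a disc.

\begin{lem}\label{lem:inner}
Let $|Y|\ge3$, and let $\beta$ and $\beta'$ be $Y$-paths with the same endpoints. Suppose that $d_U(\beta,\beta')$ is finite whenever $\hull(U)=Y$. Then $\beta-\beta'$ is congruent modulo $B_4$ to a sum of twists about blocks properly contained in $Y$.
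\end{lem}

\begin{proof}
Let $\mathcal M$ consist of the monotone paths with the given endpoints. Let $\mathcal W$ consist of the subsurfaces of $Y$, and $\mathcal L$ of those with hull $Y$. The two paths differ by a $Y$-move and a tame move, so Lemma \ref{lem:chain} applies. In the resulting sequence, each tame move changes the path by an element of $B_4$. By \eqref{eq:slide}, each $V$-move changes it by a $\hull(V)$-twist modulo $B_4$, and $\hull(V)\ne Y$.
\end{proof}

A subsurface \emph{surrounds} a disc $D$ if it is disjoint from the interior of $D$ and its hull properly contains $D$.

\begin{lem}\label{lem:outer}
Let $D$ be a disc containing $p$, and let $\gamma$ and $\gamma'$ be $D$-paths whose $p$-edges are parallel. Suppose that $d_U(\gamma,\gamma')$ is finite whenever $U$ surrounds $D$. Then for some $h\in\PMCG(D)^*$, the paths $h\gamma$ and $\gamma'$ are joined by finitely many tame moves through $D$-paths.
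\end{lem}

\begin{proof}
Let $\mathcal M$ be the set of pairs of endpoints of $D$-paths. Let $\mathcal W$ consist of the subsurfaces disjoint from the interior of $D$, and $\mathcal L$ of those that surround $D$. A pair $\{x,y\}\in\mathcal M$ cuts every $U\in\mathcal L$. Otherwise $\hull(U)\subset[x,y]$, so that $U$ lies in the pair of pants $[x,y]\setminus D$ and cannot surround $D$.

Fill in the punctures of $D$ other than $p$, and then isotope equators off $D$. This defines an order-preserving retraction $\X^*\to M(D)$. It takes $p$-edges to members of $\mathcal M$, and it takes the $p$-edge of a $D$-path to the endpoints of that path. It takes intervals containing $p$ to intervals containing $D$. So parallelism gives a finite sequence in $\mathcal M$, from the endpoints of $\gamma$ to those of $\gamma'$, in which consecutive members lie in a common interval $J$. The group $\PMCG(J\setminus D)$ has finitely many orbits on the members of $\mathcal M$ in $J$. Consecutive members are therefore equal, or differ by a $(J\setminus D)$-move and a tame move.

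Lemma \ref{lem:chain} now removes all moves in subsurfaces surrounding $D$. Moves in the annulus about $\partial D$ are trivial. For each remaining $V$-move $u\to gu$, the hull of $V$ is disjoint from $D$. Treat $u$, $V$ and $D$ as standard, and choose a standard $u_0\in\mathcal M$ disjoint from $V$. Then $u\to u_0=gu_0\to gu$ is a pair of tame moves. So the endpoints of $\gamma$ and $\gamma'$ are joined by tame moves alone.

Recall that $\PMCG(D)^*$ fixes $\mathcal M$ pointwise and has finitely many orbits on the $D$-paths with given endpoints. We can therefore lift the tame moves one at a time to tame moves of $D$-paths, starting from $\gamma$. We arrive at a $D$-path with the same endpoints as $\gamma'$. Some $h\in\PMCG(D)^*$ takes it to a path that is tame together with $\gamma'$. Apply $h$ to the whole sequence.
\end{proof}

\subsection{The normal form}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
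By Corollary \ref{cor:twists}, $z$ is congruent to a sum of twists. Since $-(g-1)\gamma=(g^{-1}-1)g\gamma$, we may take all coefficients to be $1$. At every stage we discard twists about blocks of weight at most $k$, as these lie in $B_{2k}$.

Call a block \emph{bad} if it is an interval, or a disc that is not a wall of $z$. Rank bad blocks by putting intervals above discs, and then by weight. Let $Y$ be a bad block of highest rank in the sum. We will replace all $Y$-twists by twists about blocks properly contained in $Y$. This process terminates, and so proves the theorem.

Fix a puncture $p\in Y$. Parts (1) and (2) of Lemma \ref{lem:labels} give $\lambda_Y(z)=0$. If $Y$ is an interval, this uses the hypothesis; if $Y$ is a disc, it uses the fact that $Y$ is not a wall. A block properly containing $Y$ would be bad and of higher rank, so no such block occurs. By part (3), the sum $\sum_j(g_j-1)\gamma_j$ of the $Y$-twists therefore has $\lambda_Y=0$. In other words, the paths $g_j\gamma_j$ can be matched bijectively with the paths $\gamma_j$ so that matched paths have $p$-edges with equal labels.

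If $Y$ is an interval, all these paths have the same endpoints. Apply Lemma \ref{lem:inner} to each matched pair.

Suppose that $Y$ is a disc. Put two of the paths in the same group when they satisfy the hypotheses of Lemma \ref{lem:outer}. Matched paths are in the same group, and so are $\gamma_j$ and $g_j\gamma_j$. We may thus treat one group at a time. Fix a path $\gamma$ in the group. By Lemma \ref{lem:outer}, each $\gamma_j$ is joined to some $h_j\gamma$ by tame moves through $Y$-paths. Then \eqref{eq:slide} gives
\[ \sum_j(g_j-1)\gamma_j\equiv_2\sum_j(g_jh_j\gamma-h_j\gamma). \]
In replacing $\gamma_j$ by $h_j\gamma$ and $g_j\gamma_j$ by $g_jh_j\gamma$, we have changed the projection to each subsurface with hull $Y$ by a finite amount. The paths on the right all have the same endpoints. So Lemma \ref{lem:inner} again applies to each matched pair.
\end{proof}

\section{Quasi-isometries preserve large discs}\label{sec:discs}

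\subsection{Sliding a twist}

In this subsection all objects are standard. The next lemma slides a $D$-twist far from $M(F)$, at a cost that does not depend on $F$ or on the size of the twist.

\begin{lem}\label{lem:escape}
For all integers $\ell\ge2$ and $r\ge0$ there is a constant $A=A(\ell,r)$ with the following property. Let $D$ be a disc of weight $\ell$, let $\gamma$ be a $D$-path, and let $F$ be a disc not contained in $D$. Then there is a $D$-path $\gamma'$ whose initial vertex is outside $N_r(M(F))$, such that
\[ \area_4\big((g-1)(\gamma-\gamma')\big)\le A\qquad\text{for all }g\in\PMCG(D). \]
\end{lem}

\begin{proof}
Let $\gamma$ run from $x$ to $y$. Choose an arc $\tau$ from $x$ to $y$ in $[x,y]\setminus D$ that meets each vertex of $\gamma$ once. By extending $\tau$ beyond $y$, we can push all the vertices of $\gamma$ along it and over any chosen disc or puncture to the right of $y$. The result is another $D$-path. The same can be done on the left.

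Suppose first that $F\not\subset[x,y]$. Then $\partial F$ meets one of the two complementary half-cylinders essentially. Choose a disc $U$ of weight $2r+4$ in that half-cylinder which is cut by $\partial F$. (Start with any disc of this weight, and apply a high power of a pseudo-Anosov supported on a large interval.) Push $\gamma$ over half of the punctures of $U$ to obtain a $D$-path $\gamma_1$, with initial vertex $x_1$.

Up to homeomorphism and the choice of side, the configuration $(D,\gamma,U)$ depends only on $\ell$ and $r$. We may therefore construct $\gamma_1$ once, in a fixed model. Lemma \ref{lem:slide} then bounds $\area_4((g-1)(\gamma-\gamma_1))$ in terms of $\ell$ and $r$. Each $h\in\PMCG(U)$ fixes $\gamma$ and commutes with $g$, so the same bound holds for $h\gamma_1$.

The vertex $hx_1$ is at distance at least $r+2$ from $M(U)$. Hence all vertices within distance $r$ of it cut $U$, and their projections to $U$ are boundedly close to that of $hx_1$. By (P3), we may choose $h$ with $d_U(hx_1,\partial F)$ so large that none of these vertices is disjoint from $\partial F$. Take $\gamma'=h\gamma_1$.

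Now suppose that $F\subset[x,y]$. Push $\gamma$ over one puncture, at bounded cost, to obtain a $D$-path from $x'$ to $y'$. If $F$ were contained in $[x',y']$ as well, it would lie in $[x,y]\setminus\tau$, which is isotopic to $D$. So $F\not\subset[x',y']$, and the first case applies to the new path.
\end{proof}

\begin{cor}\label{cor:exact}
If $D$ and $F$ are discs and $M(D)\subset N_r(M(F))$ for some $r$, then $F\subset D$. \qed
\end{cor}

\subsection{The image of a disc}

\begin{prop}\label{prop:key}
Let $f$ be a $K$-quasi-isometry of $\X$, and let $D$ be a disc with $|D|>4K^3$. There is a disc $\varphi(D)$ with the following properties.
\begin{enumerate}
\item We have $|\varphi(D)|\ge|D|/K$ and $f(M(D))\subset N_{K|D|}\big(M(\varphi(D))\big)$.
\item If $F$ is a disc and $f(M(D))\subset N_r(M(F))$ for some $r$, then $F\subset\varphi(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a puncture $p\in D$, and let $T$ be the Dehn twist about $\partial D$. Annular projection assigns an integer $\tw(x)$ to each equator $x\notin M(D)$. For a universal integer $c$, adjacent vertices have twisting numbers within $c$ of each other, and $|\tw(T^nx)-\tw(x)-n|\le c$. If an edge $e$ has an endpoint outside $M(D)$, let $\tw(e)$ be the twisting number of one such endpoint. For a chain $z=\sum n_ee$, put
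\[ \theta(z)=\sum_{p\text{-edges }e}n_e\tw(e). \]

Suppose that a closed path of length $L$ does not meet both of $M_\pm(D)$. Cut it at its visits to $M(D)$. Each piece has signed count of $p$-edges equal to zero, so $|\theta|$ is bounded on the path in terms of $L$. This applies whenever $L<2|D|$. In particular, $\theta$ is finite on $B_{8K^3}$.

\medskip\noindent\emph{Step 1: finding a wall.}
Put $k=4K^2$. Fix a standard $D$-path $\gamma$ and an infinite nonstandard integer $n$. The cycle $z=(T^n-1)\gamma$ has $\theta(z)$ infinite.

Each standard $x\in M(D)$ is an endpoint of a standard $D$-path $\gamma_x$, and $z\equiv_2(T^n-1)\gamma_x$ by \eqref{eq:slide}. Therefore
\begin{equation}\label{eq:near}
f_\#z\text{ is congruent modulo }B_{2k}\text{ to a cycle within distance }K|D|\text{ of }f(x).
\end{equation}
If a ball of radius $s$ meets both $M_-([a,b])$ and $M_+([a,b])$, then its center is within $3s$ of $a$. The set $f(M(D))$ is unbounded, so \eqref{eq:near} shows that $f_\#z$ satisfies the hypothesis of Theorem \ref{thm:normal}. Write $f_\#z\equiv_k\sum z_j$, where the $z_j$ are twists about walls of $f_\#z$.

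Applying $\bar f_\#$ gives $z-\sum\bar f_\#z_j\in B_{8K^3}$. Hence $\theta(\bar f_\#z_j)$ is infinite for some $j$. Let $E$ be the corresponding wall, and put $\ell=|E|$. The closed path $\bar f_\#z_j$ has length at most $2K\ell$, and it must meet both of $M_\pm(D)$. Thus $\ell\ge|D|/K$. Since $E$ is a wall, \eqref{eq:near} gives
\begin{equation}\label{eq:wall}
d(f(x),M(E))\le K|D|\qquad\text{for every standard }x\in M(D).
\end{equation}
So far $E$ is only a nonstandard disc. It remains to prove that it is standard and satisfies (2).

\medskip\noindent\emph{Step 2: a standard approximation.}
Fix an integer $r\ge0$. Put $r_0=2K^2\ell+2K$, and let $A=A(\ell,r+r_0)$ be the constant of Lemma \ref{lem:escape}. The twist $z_j$ is represented by a sequence of standard twists. Choose a term $\zeta=(g-1)\beta$ of this sequence, about a standard disc $E'$ of weight $\ell$, such that the standard closed path $w=\bar f_\#\zeta$ satisfies
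\begin{equation}\label{eq:large}
|\theta(w)|>2K\ell\,(4c+1)(4K\ell+4KA).
\end{equation}

Let $F$ be any disc, standard or not, with $F\not\subset E'$. Lemma \ref{lem:escape}, applied termwise, gives an $E'$-path $\beta'$ whose initial vertex $y$ satisfies
\begin{equation}\label{eq:far}
d(y,M(F))>r+r_0.
\end{equation}
The closed path $w'=\bar f_\#(g-1)\beta'$ is based at $\bar f(y)$ and has length at most $2K\ell$. Moreover, $w-w'$ is a sum of at most $A$ closed paths $c_i$, each of length at most $4K$.

\medskip\noindent\emph{Claim.} The path $w'$ meets $M(D)$. Furthermore, for some integer $m\ne0$, the cycle $mz$ is congruent modulo $B_{8K}$ to a cycle within distance $2K\ell$ of $\bar f(y)$.

\medskip
For an integer $t$ and a chain $\sigma$, let $\sigma_{>t}$ be the part of $\sigma$ carried by the edges $e$ for which $\tw(e)$ is defined and exceeds $t$. Let $m(t)$ be the signed count of $p$-edges in $w_{>t}$. Then $\theta(w)=\sum_tm(t)$ and $|m(t)|\le2K\ell$. The paths $w$, $w'$ and $c_i$ have at most $4K\ell+4KA$ edges in total. By \eqref{eq:large}, there is a standard $t$ with $m=m(t)\ne0$ that is more than $2c$ away from the twisting number of each of these edges.

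For this $t$, the truncation of each of our closed paths is either the whole path or a sum of subpaths with endpoints in $M(D)$. The truncations of the $c_i$ have crossing number zero, since $4K<|D|$. Hence $w'_{>t}$ has crossing number $m$, and so $w'$ contains a vertex $v\in M(D)$.

Because $T^n$ fixes $M(D)$ pointwise, each $(T^n-1)(c_i)_{>t}$ lies in $B_{8K}$. The chain $w_{>t}$ is standard, so \eqref{eq:slide} applies to it. We obtain
\[ mz\equiv(T^n-1)w_{>t}\equiv(T^n-1)w'_{>t}\pmod{B_{8K}}. \]
Finally, $w'$ lies within $K\ell$ of $v$, and $T^n$ fixes $v$. So the last cycle lies within $2K\ell$ of $\bar f(y)$. This proves the claim.

\medskip\noindent\emph{Step 3: conclusion.}
Suppose that $E\not\subset E'$, and take $F=E$. By the claim, $mf_\#z$ is congruent modulo $B_{8K^2}=B_{2k}$ to a cycle within $r_0$ of $y$. Since $E$ is a wall, this contradicts \eqref{eq:far}. Therefore $E\subset E'$. The two discs have the same weight, so $E=E'$. Thus $E$ is standard, and \eqref{eq:wall} proves (1) with $\varphi(D)=E$.

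Now let $F$ be a standard disc with $f(M(D))\subset N_r(M(F))$, and carry out Step 2 for this $r$. Again $E'=E$. If $F\not\subset E$, the claim gives $v\in M(D)$ with $d(f(v),y)\le r_0$, which contradicts \eqref{eq:far}. This proves (2).
\end{proof}

For $n\ge2$, let $\D_n$ be the set of discs of weight at least $n$, ordered by inclusion. One disc covers another in this poset exactly when it contains it and has one more puncture.

\begin{cor}\label{cor:iso}
There is an integer $n$, depending only on $K$, such that $\varphi$ is an order isomorphism from $\D_n$ onto $\D_{n'}$ for some $n'$, where $n,n'\ge3$.
\end{cor}

\begin{proof}
Let $\bar\varphi$ be the map that Proposition \ref{prop:key} associates to $\bar f$, and put $w_0=4K^3+1$. If $V\subset D$, then $M(D)\subset M(V)$. So property (2) shows that $\varphi$ and $\bar\varphi$ preserve inclusion. If $|D|\ge Kw_0$, then $M(D)$ lies in a neighborhood of $M(\bar\varphi\varphi(D))$. Corollary \ref{cor:exact} gives $\bar\varphi\varphi(D)\subset D$.

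Put $w_1=Kw_0+1$, and suppose that $|D|\ge w_1$ but $D_1=\bar\varphi\varphi(D)$ is a proper subdisc of $D$. By (P3), there is a disc $V\subset D$ of weight $|D|-1$ such that $\partial V$ and $\partial D_1$ fill $D$. However, the disc $\bar\varphi\varphi(V)$ lies in both $V$ and $D_1$, which is impossible. Hence $\bar\varphi\varphi$ is the identity on $\D_{w_1}$, and by symmetry so is $\varphi\bar\varphi$.

Both maps therefore preserve strict inclusions in $\D_{w_1}$. It follows that $\varphi$ takes covering pairs in $\D_{Kw_1}$ to covering pairs. Any two discs are both disjoint from some third disc of large weight, and disjoint discs have a common upper bound. So $|\varphi(D)|-|D|$ is a constant $s$ on $\D_{Kw_1}$.

Take $n=K^3w_1$ and $n'=n+s\ge K^2w_1$. If $|E|\ge n'$, then $|\bar\varphi(E)|\ge Kw_1$, and so $|\bar\varphi(E)|=|E|-s\ge n$. Thus $\varphi(\D_n)=\D_{n'}$.
\end{proof}

\section{Reconstructing the surface}\label{sec:reconstruct}

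\subsection{The poset of discs}

\begin{prop}\label{prop:poset}
If $n,n'\ge3$, then every order isomorphism $\varphi\colon\D_n\to\D_{n'}$ is induced by a homeomorphism of $\Sigma$.
\end{prop}

\begin{proof}
Two discs are disjoint exactly when they have an upper bound but no least upper bound. Indeed, disjoint discs can be joined along many different arcs, while a disc containing two overlapping discs contains the hull of their union. So $\varphi$ preserves disjointness.

\medskip\noindent\emph{Sharing pairs.}
Let $D_1\ne D_2$ be discs of weight $n$ in a disc $Y$ of weight $n+1$. Each $D_i$ is obtained from $Y$ by cutting off a single puncture along an arc $a_i$ with endpoints on $\partial Y$. Call $\{D_1,D_2\}$ a \emph{sharing pair} if $a_1$ and $a_2$ can be made disjoint. The two arcs then cut off different punctures. What remains is a disc of weight $n-1$, the \emph{spine} of the pair.

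The pair is a sharing pair exactly when there are disjoint discs $E_1,E_2\in\D_n$ such that each $E_i$ is disjoint from $D_i$ but not from $Y$. If such discs exist, then $\partial E_i\cap Y$ is a nonempty collection of arcs parallel to $a_i$, so $a_1$ and $a_2$ are disjoint. Conversely, we can build $E_i$ by joining the piece cut off by $a_i$ to punctures outside $Y$.

Thus $\varphi$ preserves sharing pairs. The largest family of weight $n$ discs in $Y$ that pairwise form sharing pairs has $n+1$ members. Therefore $n=n'$.

\medskip\noindent\emph{Extending to smaller discs.}
Call sharing pairs $\{D,D_1\}$ and $\{D,D_2\}$ \emph{related} if some $E\in\D_n$ is disjoint from $D_1$ and $D_2$ but not from $D$. An arc of $\partial E\cap D$ then cuts $D$ into a once-punctured piece and a disc of weight $n-1\ge2$. The latter is the spine of both pairs.

Conversely, fix a disc $V$ of weight $n-1$. The discs covering $V$ correspond to arcs from $\partial V$ to punctures outside $V$. Form the complex whose simplices are collections of disjoint arcs of this kind with distinct terminal punctures. Its edges are the sharing pairs with spine $V$, and two edges of a triangle are related. This complex is connected, by \cite[Proposition 7.2]{HW} applied to large intervals containing $V$. The link of each vertex is the corresponding complex for a larger disc, so it too is connected. Hence any two pairs with spine $V$ are joined by a sequence of related pairs.

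It follows that $\varphi$ induces a bijection of the discs of weight $n-1$. This extension preserves order, because $V\subset D$ with $|D|=n$ holds exactly when $V$ is the spine of a pair containing $D$. Repeating the argument, we extend $\varphi$ to an automorphism of $\D_2$.

\medskip\noindent\emph{Extending to equators.}
A \emph{half} is the set of all discs on one side of an equator. Given two discs, consider the set of discs disjoint from both, and join two of its members when they are nested. Keep only the connected components that contain discs of unbounded weight. There are two such components if the given discs together separate $e_-$ from $e_+$, and there is one otherwise. When there are two, both are halves. Every half arises in this way, from two discs filling an interval. So $\varphi$ permutes the halves.

Each half of an equator consists of the discs disjoint from all members of the other half. Hence $\varphi$ permutes the equators. An equator is disjoint from $\partial D$ exactly when one of its halves contains $D$. Two equators are disjoint exactly when a half of one is contained in a half of the other. We have thus extended $\varphi$ to an automorphism of the curve graph of $\Sigma$. Every automorphism of the curve graph of an infinite-type surface is induced by a homeomorphism \cite{BDR}.
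\end{proof}

\subsection{Assembling the pieces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be a $K$-quasi-isometry, and let $n$ be given by Corollary \ref{cor:iso}. By Proposition \ref{prop:poset}, some $h\in\MCG^\pm(\Sigma)$ agrees with $\varphi$ on $\D_n$. Replace $f$ by $h^{-1}f$, and put $r=Kn$. Proposition \ref{prop:key} now says that
\[ f(M(D))\subset N_r(M(D))\qquad\text{for every disc }D\text{ of weight }n. \]
We will show that $f$ moves each vertex by at most $3r$.

Let $x$ be a vertex, and put $y=f(x)$. Choose an interval $U=[a,x]$ of weight greater than $n$, with $a$ so far to the left that $d(y,M_-(U))>r$. Suppose that also $d(y,M_+(U))>r$. Then every vertex within $r$ of $y$ cuts $U$, with projection boundedly close to that of $y$. By (P3), there is a disc $D\subset U$ of weight $n$ such that none of these vertices is disjoint from $\partial D$. But $x\in M(D)$, so $y\in N_r(M(D))$. This is a contradiction.

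Hence some $y_+\ge x$ lies within $r$ of $y$. By symmetry, so does some $y_-\le x$. Then $d(x,y_+)\le d(y_-,y_+)\le2r$, and so $d(x,y)\le3r$.

Finally, suppose that $h\in\MCG^\pm(\Sigma)$ has bounded displacement on $\X$. For each disc $D$, the set $M(D)$ lies in a neighborhood of $M(hD)$. Corollary \ref{cor:exact} gives $hD\subset D$, and comparing weights gives $hD=D$. So $h$ preserves every disc, hence every half, and hence every curve. By the Alexander method \cite{HMV}, $h$ is trivial.
\end{proof}

\section{Looking towards other translatable surfaces}\label{sec:further}

Theorem \ref{thm:main} concerns a single surface, and Corollary \ref{cor:ladder} falls well short of classifying translatable surfaces up to quasi-isometry. The loops of the guiding example exist in the ladder too, with handles in place of punctures. What we lack there is an analogue of Theorem \ref{thm:fill}. Its proof uses the fact that a bounded loop moves a bounded set of punctures, all of which can be filled in at once. The handles moved by a bounded loop in the ladder may cross one another, so they cannot be removed in this way.

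A different difficulty arises for the genus-zero surfaces with end space $X_{\alpha,2}$, where $\alpha\ge2$ is a successor ordinal. There an interval of bounded weight contains subsurfaces of arbitrarily large complexity, so the induction in Lemma \ref{lem:chain} is unavailable.

\begin{question}
Let $S$ be a stable translatable surface whose mapping class group is CB-generated but not coarsely bounded. Is every quasi-isometry of $\MCG(S)$ at bounded distance from an extended mapping class? In particular, is this true for the ladder?
\end{question}

\end{document}
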